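# Tight Approximation Hardness for Job Shop Scheduling on a Fixed Number of Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider non-preemptive job shop scheduling on a fixed number $m$ of machines. Running the jobs one at a time approximates the makespan within a factor of $m$. No polynomial-time algorithm with a smaller constant ratio is known, even for $m=2$. The strongest known hardness result for fixed $m$ only excludes an approximation scheme.

We prove that the trivial algorithm is optimal. Under the Exponential Time Hypothesis, for every fixed $m\ge 2$ and $\varepsilon>0$, the makespan has no polynomial-time $(m-\varepsilon)$-approximation. The same tight bound holds for total completion time. For the makespan on two machines, we prove the bound $2-\varepsilon$ under the weaker assumption $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

Our reductions start from the chains that Das and Sun used to encode common supersequences in resource scheduling. We combine them with a two-prover game whose honest answers can be listed in advance, without knowing a witness.

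## 1 Introduction

In a job shop, each job is a sequence of operations, and each operation needs a specified machine for a specified time. Minimizing the makespan is strongly NP-hard already on two machines [10]. In 1978, Gonzalez and Sahni [12] analyzed elementary rules that achieve ratio $m$ on $m$ machines. When $m$ is fixed and jobs may have arbitrarily many operations, this ratio has, to our knowledge, never been improved.

Schuurman and Woeginger [22] included job shops among their ten open problems in scheduling. They asked, among other things, for hardness that grows with the number of machines, and whether two machines admit a PTAS. Mastrolilli and Svensson [18] proved nearly logarithmic hardness when the number of machines grows with the input. They also excluded a PTAS for two machines unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$. For each fixed $m\geq 2$, this left the best achievable ratio between a constant slightly above $1$ and $m$.

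**This paper.** We show that the answer is $m$ under the Exponential Time Hypothesis (ETH). No efficient algorithm can distinguish instances in which all machines can be kept busy almost all the time from instances in which almost no work can be done in parallel.

**Problem definition.** An instance has $m$ machines and $n$ jobs. A job is a sequence of operations, each with a machine and a non-negative integer length. A job may visit a machine many times. A ***schedule*** gives each operation a start time, after which it runs without interruption. An operation cannot start before its predecessor in the job completes. Of any two operations on the same machine, one must complete no later than the other starts.

Let $C_j$ be the completion time of job $j$. The problems $Jm\|C_{\max}$ and $Jm\|\sum C_j$ ask to minimize $\max_j C_j$ and $\sum_j C_j$, respectively. We write $P$ for the total length of all operations and $N$ for the input size.

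Every schedule has makespan at least $P/m$, so running the jobs one at a time is an $m$-approximation. Likewise, the $j$-th completion time in any schedule is at least $1/m$ times the total length of the $j$ shortest jobs. Hence running the jobs one at a time, shortest first, is an $m$-approximation for $\sum C_j$.

We use ETH through its standard consequence that 3SAT with $M_0$ clauses cannot be decided in time $2^{o(M_0)}$ [14].

**Our contribution.**

- **(Any fixed number of machines.) [Section 4]** Neither of the two trivial algorithms can be improved.

  **Theorem 1.1.** *Assume ETH. For every fixed $m\ge2$ and $\varepsilon>0$, there is no polynomial-time $(m-\varepsilon)$-approximation for $Jm\|C_{\max}$. For some $\gamma'=\gamma'(m,\varepsilon)>0$, there is none even with running time $N^{(\log N)^{\gamma'}}$.*

  **Theorem 1.2.** *Theorem 1.1 also holds for $Jm\|\sum C_j$.*

- **(Two machines.) [Section 5]** Under the assumption that was used in [18] to exclude a PTAS, we obtain the optimal factor.

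  **Theorem 1.3.** *For every $\varepsilon>0$, there is no polynomial-time $(2-\varepsilon)$-approximation for $J2\|C_{\max}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.*

Theorem 1.1 also determines the approximability of precedence-constrained scheduling on $m$ unrelated machines (Corollary 4.4). All our reductions are deterministic.

### 1.1 Technical Overview

**From chains to words.** Das and Sun [4] prove lower bounds for resource scheduling with *chains*, in which long tasks alternate with zero-length tasks that need the whole resource. Chains whose long tasks have equal length can run together, while other chains obstruct one another. Replacing each letter of a word by a chain makes a schedule behave like a common supersequence.

We use the same encoding in a job shop. A job does all its real work on one home machine, and it makes zero-length visits to the other machines in between. Jobs then behave like words, and two of them can work simultaneously essentially only while they read the same letter.

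**The gap that is needed.** To reach the factor $m$, a satisfiable formula must give words in which almost every letter is read by $m$ words at once. An unsatisfiable formula must give words in which almost no letter can be read even by two.

We let each word list a sequence of answers in a two-prover game, so that equal letters mean consistent answers. A game of small value then gives the second property. The first is the difficulty. Almost every listed answer must be used, although the reduction does not know a satisfying assignment.

**Listing honest answers in advance.** We mask the satisfying assignment with coins, as in a zero-knowledge proof, and let the coins run through the states of a counter. The honest answers needed by one word differ from the raw coins by a triangular change of coordinates. A word can follow any such change by pausing for a small fraction of the time. Thus the assignment determines only when the words pause, and the words themselves do not depend on it.

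**Keeping the number of jobs small.** Our encoding has size exponential in a power of the number of jobs whose home is not the last machine. For Theorem 1.1 we bundle many questions into one word, which gives a subexponential reduction. For Theorem 1.3 we put only constantly many words on the first machine. They announce answers through their relative offsets, and the reduction becomes quasi-polynomial.

**Operations of length zero are only a convenience.** By our definition, such an operation cannot be executed strictly inside another operation on its machine. Appendix A shows how to make all lengths positive with negligible loss. All three theorems therefore hold for positive integer lengths.

### 1.2 Related Work

**Algorithms and hardness.** General job shops admit polylogarithmic approximations [24, 11]. There is a PTAS if both $m$ and the number of operations per job are fixed [17]. With preemption, ratio $3/2$ is achievable on two machines [23], and ratio $2+\varepsilon$ for every fixed $m$ [2]. Our results show that neither guarantee extends to non-preemptive schedules.

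The $5/4$ hardness of Williamson et al. [25] uses an unbounded number of machines. Davies et al. [5] studied the generalization of job shops to arbitrary precedence constraints. Guruswami, Ren and Tang [13] recently proved super-constant hardness for its unit-length case, again with unboundedly many machines.

**Origins of the tools.** The translation from words to chains follows [4]. Jobs with geometrically separated operation lengths go back to Feige and Scheideler [9]. The closest earlier work is the two-machine reduction of Mastrolilli and Svensson [18]. It already alternates long and zero-length operations, combines logarithmically many lengths into blocks, and sets a long job against many short ones.

Our masking gadget adapts the private protocol of Feige, Kilian and Naor [8] and one-time truth tables [15]. Testing the consistency of the parties' views follows [16]. Bundling questions to get a subexponential reduction is in the spirit of [1]. Tests in which either all provers agree or hardly any two agree were used by Feige [7].

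## 2 Chains and Blocks: a Toolbox for Job Shop Lower Bounds

Throughout, $m\ge2$ is fixed and $\zeta\le 1/2$ is a constant whose reciprocal is an integer.

**What is a chain?** Fix integers $r\ge2$ and $K\ge1$. For a machine $i$ and a ***type*** $f\in[K]$, the chain $C(i,f)$ consists of $r^{K-f}$ repetitions of the following pattern: one ***long*** operation of length $r^f$ on machine $i$, followed by one zero-length operation on each other machine. Every chain has total length $r^K$. Each of our jobs is a concatenation of chains with the same $i$, which we call its ***home***.

The ***overlap*** of two operations is the length of time during which both run.

### 2.1 Useful Properties of Chains

**Property 2.1.** *Chains of the same type with distinct homes can be executed together in time $r^K$.*

*Proof.* Run their $a$-th long operations during $[(a-1)r^f,ar^f]$. At time $ar^f$ no machine is in the middle of an operation, so the zero-length operations can be executed then. ∎

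**Property 2.2.** *In any schedule of $n$ such jobs, the total overlap between long operations of different types is at most $nP/r$.*

*Proof.* Let $o$ be a long operation of type $f$ on machine $i$. No other job with home $i$ overlaps $o$. A job with a different home visits machine $i$ between any two of its long operations, and this visit cannot occur strictly inside $o$. So at most one of its long operations overlaps $o$. The operations of smaller type therefore overlap $o$ by at most $nr^{f-1}$ in total. Now sum over $o$. ∎

### 2.2 Reduction from Word Systems to Job Shops

A ***word system*** consists of $n$ non-empty words over an alphabet $\Sigma$ with $|\Sigma|\geq 2$. Each word has a home in $[m]$. Let $\ell$ be the total length of the words. We use two notions of execution.

- A ***lockstep run*** is a sequence of steps that consumes all words from left to right. A step chooses a letter $\sigma$ and a set of words with distinct homes whose next letter is $\sigma$. It consumes that letter from each of them.
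- A ***fluid run*** processes each letter occurrence $o$ during a set $I(o)\subseteq[0,\infty)$ of measure $1$, which is a finite union of half-open intervals. The occurrences in one word are processed one after another. Occurrences with the same home receive disjoint sets.

The ***matched overlap*** of a fluid run is the sum of $|I(o)\cap I(o')|$ over all unordered pairs of distinct occurrences of the same letter. A word system is ***$\zeta$-sequential*** if every fluid run has matched overlap at most $\zeta\ell$.

One type per letter would be too expensive. We represent letters by sets of types with small intersections, as in the designs of [19].

**Lemma 2.3.** *Let $g\geq 1$ be an integer, $b=\lceil\log_2|\Sigma|\rceil$ and $K=6g^2b$. In time $(6g)^{O(gb)}$ we can find sets $F_\sigma\subseteq[K]$ for $\sigma\in\Sigma$, each of size $gb$, such that any two share at most $b$ elements.*

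The proof is in Appendix A.

**Lemma 2.4.** *Let $\Pi$ be a word system in which $n^*\ge1$ words have a home other than $m$. In time*
$$\mathrm{poly}(\ell)\cdot(n/\zeta)^{O((n^*/\zeta)^2\log|\Sigma|)}$$
*we can compute an integer $B$ and a job shop instance with one job of length $B|w|$ for each word $w$. Thus $P=B\ell$. The following statements hold.*

***Part 1:*** *Every lockstep run gives a schedule in which a job completes by time $Ba$ if its word is finished in step $a$.*

***Part 2:*** *If $\Pi$ is $\zeta$-sequential, then in every schedule the work done by any time $x$ is at most $x+2m\zeta P$. In particular, the makespan is at least $(1-2m\zeta)P$.*

**The construction.** Put $r=n/\zeta$ and $g=n^*/\zeta$, and apply Lemma 2.3. A ***lap*** of letter $\sigma$ at home $i$ is the concatenation of the chains $C(i,f)$ for $f\in F_\sigma$, in increasing order of $f$. A ***block*** consists of $n$ laps and has length $B=ngb\,r^K$. We obtain the job of a word by replacing each letter by its block. There are at most $mB\ell$ operations, which gives the time bound.

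*Proof of Part 1.* Give each step an interval of length $B$. The participating jobs have distinct homes and the same sequence of types. Apply Property 2.1 chain by chain. ∎

*Proof of Part 2.* If $a$ long operations run at some moment, then $a\le1+\binom a2$. So it suffices to bound the total overlap of all pairs of long operations by $2m\zeta P$. Every pair belongs to at least one of three classes.

*Different types.* These pairs contribute at most $\zeta P$ by Property 2.2.

*Blocks of the same letter.* The sets of times at which the blocks are processed form a fluid run, after scaling time by $1/B$. So these pairs contribute at most $B\cdot\zeta\ell=\zeta P$.

*The same type, in blocks of different letters.* Charge each such overlap to the operation with the larger home. The other operation then belongs to one of the $n^*$ jobs whose home is not $m$.

Cut time whenever a block completes. This gives at most $\ell$ periods, and in each period every unfinished job has one current letter. Fix a period and a job with current letter $\sigma$. Call $f\in F_\sigma$ *exposed* if $f\in F_{\sigma'}$ for some $\sigma'\ne\sigma$ that is the current letter of one of the $n^*$ jobs. Only work on exposed types is charged, and each unit of it is charged at most $m-1$ times.

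At most $n^*b=\zeta|F_\sigma|$ types are exposed, and the block is periodic with period $B/n$. Hence, if the job does $w$ units of work in the period, at most $\zeta(w+B/n)$ of them have an exposed type. Summing over $n$ jobs and at most $\ell$ periods gives at most $2\zeta P$. So this class contributes at most $2(m-1)\zeta P$.

The three bounds add up to $2m\zeta P$. ∎

## 3 A Game Whose Honest Answers Can Be Listed in Advance

### 3.1 Revisiting PCPs and Parallel Repetition

A ***projection game*** $\mathcal G$ is a bipartite multigraph $(U,V,E)$ with a label set at each vertex. Each edge $e=(u,v)$ carries a map $\pi_e$ from the labels of $u$ to the labels of $v$, and parallel edges carry the same map. A left labeling $\omega$ and a right labeling $\lambda$ satisfy $e$ if $\pi_e(\omega(u))=\lambda(v)$. The ***value*** of $\mathcal G$ is the largest fraction of edges that can be satisfied. By averaging, randomized labelings do no better.

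The game $\mathcal G^t$ has vertex sets $U^t,V^t$ and edge set $E^t$. Its labels and maps are taken coordinatewise.

We use two published results.

**Theorem 3.1** (Dinur [6], using [3]; bounded occurrence by [20]). *There are constants $\eta>0$ and $\Delta$ and a polynomial-time map from 3CNF formulas with $M_0$ clauses to 3CNF formulas $\Phi$ with $M\le M_0\,\mathrm{polylog}(M_0)$ clauses, with the following properties. Each clause of $\Phi$ has three distinct variables, and each variable occurs in at most $\Delta$ clauses. If the input is satisfiable, so is $\Phi$. Otherwise every assignment violates at least $\eta M$ clauses of $\Phi$.*

**Theorem 3.2** (Raz [21]). *For all $\eta'>0$ and $a\ge2$ there is $c_0>0$ with the following property. If $\mathcal G$ has value at most $1-\eta'$ and at most $a$ labels per vertex, then $\mathcal G^t$ has value at most $2^{-c_0t}$ for every $t$.*

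From now on, $\Phi$ is a formula produced by Theorem 3.1. We may assume that $M$ exceeds any given constant.

### 3.2 Constructing the Game

Arithmetic in this subsection is over $\mathbb F_2$. For a clause $\kappa$, let $\chi_\kappa:\mathbb F_2^3\to\mathbb F_2$ be the indicator of the assignment that violates it.

**Wires.** Each variable $x$ has two one-bit wires, $\mathsf{mask}_x$ and $\mathsf{val}_x$. We write $\mathsf{mask}|_\kappa$ and $\mathsf{val}|_\kappa$ for the triples belonging to the variables of $\kappa$. Each clause $\kappa$ has a one-bit wire $\mathsf{out}_\kappa$. It also has two wires $\mathsf{pad}_\kappa$ and $\mathsf{tab}_\kappa$, whose values are functions $\mathbb F_2^3\to\mathbb F_2$.

**Checkers.** Each clause has three ***checkers***, and each checker sees five wires. A ***view*** is a pair $(a,\rho)$ with $a\in\mathbb F_2^3$ and $\rho:\mathbb F_2^3\to\mathbb F_2$, so it consists of 11 bits. A checker's view assigns values to its wires as follows.

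| Checker | Three variable wires | Fourth wire | Fifth wire |
|---|---|---|---|
| $(\kappa,1)$ | $\mathsf{mask}\vert_\kappa=a$ | $\mathsf{pad}_\kappa=\rho$ | $\mathsf{tab}_\kappa=\rho+\chi_\kappa(\,\cdot+a)$ |
| $(\kappa,2)$ | $\mathsf{val}\vert_\kappa=a$ | $\mathsf{pad}_\kappa=\rho$ | $\mathsf{out}_\kappa=\rho(a)$ |
| $(\kappa,3)$ | $\mathsf{val}\vert_\kappa=a$ | $\mathsf{tab}_\kappa=\rho$ | $\mathsf{out}_\kappa=\rho(a)$ |

For padding, we allow up to $4M$ ***dummy*** checkers. A dummy sees five private one-bit wires and has a single view, which sets them to zero.

**The game $\mathcal G$.** The left vertices $U$ are the checkers, and their labels are views. A wire seen by $\nu$ checkers gives $\nu$ right vertices, whose labels are the values of that wire. Note that $\nu\le2\Delta$.

Put $\Delta^*=(2\Delta)!$. Join each of these $\nu$ right vertices to each of the $\nu$ checkers by $\Delta^*/\nu$ parallel edges. An edge maps a view to the value it assigns to the wire. Every right vertex has degree $\Delta^*$, and every checker has degree $5\Delta^*$.

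**Lemma 3.3.** *For every $\delta>0$ there is a constant $t=t(\delta)$ such that, if $\Phi$ is unsatisfiable, then $\mathcal G^t$ has value at most $\delta$.*

*Proof.* Take optimal labelings of $\mathcal G$. The right vertices of one wire have identical constraints, so we may assume that they have the same label. This gives every wire a value. If the three checkers of $\kappa$ agree with all their wires, then
$$\chi_\kappa(\mathsf{val}|_\kappa+\mathsf{mask}|_\kappa)=\mathsf{tab}_\kappa(\mathsf{val}|_\kappa)+\mathsf{pad}_\kappa(\mathsf{val}|_\kappa)=\mathsf{out}_\kappa+\mathsf{out}_\kappa=0 .$$
The assignment $\mathsf{val}+\mathsf{mask}$ violates at least $\eta M$ clauses. For each of them, some checker disagrees with one of its wires, and this violates $\Delta^*$ edges. There are $5\Delta^*|U|\le35\Delta^*M$ edges, so the value is at most $1-\eta/35$. Apply Theorem 3.2. ∎

**Honest answers.** Suppose that $x^*$ satisfies $\Phi$. Introduce one binary ***coin*** for each variable and eight for each clause. A checker of $\kappa$ ***owns*** the eight coins of $\kappa$ and the three coins of its variables. Dummies own no coins.

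Given any setting of the coins, read $\mathsf{mask}$ from the variable coins and $\mathsf{pad}$ from the clause coins. Then set
$$\mathsf{val}=\mathsf{mask}+x^*,\qquad \mathsf{tab}_\kappa=\mathsf{pad}_\kappa+\chi_\kappa(\,\cdot+\mathsf{mask}|_\kappa),\qquad \mathsf{out}_\kappa=\mathsf{pad}_\kappa(\mathsf{val}|_\kappa),$$
and set the dummy wires to zero. We call these the ***honest wire values***.

Suppose the coins owned by the checkers of $\kappa$ read $(a,\rho)$. The ***honest views*** of the three checkers are, in order,
$$(a,\rho),\qquad (a+x^*|_\kappa,\ \rho),\qquad (a+x^*|_\kappa,\ \rho+\chi_\kappa(\,\cdot+a)). \tag{1}$$
They agree with all the honest wire values. For the wire $\mathsf{out}_\kappa$ of the third checker, this uses $\chi_\kappa(x^*|_\kappa)=0$.

### 3.3 Following the Honest Answers by Pausing

Call a map $\psi:\mathbb F_2^H\to\mathbb F_2^H$ ***triangular*** if $\psi(\theta)_l=\theta_l+g_l(\theta_1,\dots,\theta_{l-1})$ for some Boolean functions $g_l$. Let $W_R$ be the sequence of the vectors $x\bmod2$, where $x$ runs through $\{0,\dots,R-1\}^H$ in lexicographic order.

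**Lemma 3.4.** *For every triangular $\psi$, the sequence $W_R$ is a subsequence of $\psi(W_{R+1})$, where $\psi$ is applied term by term.*

*Proof.* Given $x\in\{0,\dots,R-1\}^H$, define $x'\in\{0,\dots,R\}^H$ one coordinate at a time by
$$x'_l=x_l+g_l(x'_1\bmod2,\dots,x'_{l-1}\bmod2).$$
Here the value of $g_l$ is read as the integer $0$ or $1$. Then $\psi(x'\bmod2)=x\bmod2$. If $x$ and $y$ first differ in coordinate $l$, then $x'$ and $y'$ agree before $l$, and $x'_l-y'_l=x_l-y_l$. So the map $x\mapsto x'$ is strictly increasing in lexicographic order. ∎

A ***bundle*** is a set of checkers, no two of which own a common coin. Given a family of bundles, a ***box*** is a product $U_1\times\dots\times U_t\subseteq U^t$ of bundles from the family.

**Lemma 3.5.** *Let $c$ and $t$ be constants. Suppose we are given a family of bundles of size at most $s$, and each checker lies in at least one and at most $c$ of them. Then we can compute integers $d\le d'\le(1+\zeta)d$ with $d'=2^{O(s\log 2s)}$, and left labelings $\omega_1,\dots,\omega_d$ of $\mathcal G^t$, in time $\mathrm{poly}(d',M)$, with the following property.*

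*If $\Phi$ is satisfiable, there are right labelings $\lambda_1,\dots,\lambda_{d'}$ such that every box has indices $z_1<\dots<z_d$ for which, for all $y\in[d]$, the pair $(\omega_y,\lambda_{z_y})$ satisfies every edge whose left end is in the box.*

We say that the box is ***active*** in the phases $z_1,\dots,z_d$. These phases depend on the box and on the satisfying assignment. The labelings $\omega_y$ depend on neither.

*Proof.* Say that two coins clash if both are owned by members of one bundle. A coin has at most $3\Delta$ owners, so it clashes with fewer than $h=33\Delta cs$ other coins. Greedily color the variable coins with $1,\dots,h$ and the clause coins with $h+1,\dots,2h$, so that clashing coins get different colors.

Put $H=2ht$, and split a vector $\theta\in\mathbb F_2^H$ into $t$ consecutive groups of $2h$ coordinates. Group $l$ defines a setting of all coins, in which each coin takes the coordinate named by its color.

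Define the left labeling $\omega[\theta]$ as follows. In the label of $(u_1,\dots,u_t)$, the view of $u_l$ is the pair $(a,\rho)$ read directly from its coins in the $l$-th setting. Dummies take their only view.

Put $R=2H/\zeta$, $d=R^H$ and $d'=(R+1)^H$. Then $d'/d\le e^{\zeta/2}\le1+\zeta$. Let $\omega_y=\omega[W_R(y)]$, where $W_R(y)$ is the $y$-th term of $W_R$.

Now suppose $\Phi$ is satisfiable, and fix $x^*$. Let $\lambda[\theta]$ be the right labeling that uses, in coordinate $l$, the honest wire values of the $l$-th setting. Put $\lambda_z=\lambda[W_{R+1}(z)]$.

Fix a box $U_1\times\dots\times U_t$. We define $\psi(\theta)$ by modifying $\theta$. For each $l$ and each non-dummy $u\in U_l$, take the 11 coordinates of group $l$ that hold the coins of $u$, and replace them by the honest view of $u$. By the definition of a bundle and the choice of colors, all these coordinates are distinct. So $\psi$ is well defined.

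By (1), a coordinate holding a variable coin changes by a constant. A coordinate holding a clause coin changes by a function of variable coordinates of the same group, and these come earlier. Thus $\psi$ is triangular.

On the box, $\omega[\psi(\theta)]$ consists of the honest views for $\theta$. Together with $\lambda[\theta]$, it therefore satisfies every edge whose left end is in the box. Lemma 3.4 gives $z_1<\dots<z_d$ with $W_R(y)=\psi(W_{R+1}(z_y))$, as required. ∎

## 4 Hardness of $(m-\varepsilon)$-Factor Approximation on $m$ Machines

We derive Theorems 1.1 and 1.2 from the following lemma.

**Lemma 4.1.** *There is a constant $\gamma=\gamma(m,\zeta)\in(0,1/5]$ such that, in time $2^{O(M^{1-\gamma}\log M)}$, we can construct from $\Phi$ a word system with $O(M^{1/4})$ words of equal length over an alphabet of size $\mathrm{poly}(M)$, with the following properties.*

***Part 1:*** *If $\Phi$ is satisfiable, there is a lockstep run with at most $(1+\zeta)\ell/m$ steps.*

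***Part 2:*** *If $\Phi$ is unsatisfiable, the system is $\zeta$-sequential.*

### 4.1 Creating the Word System

**Parameters.** Choose integers $c$ and $T$, and then $\delta>0$, such that
$$\xi:=T^2\delta+2\left(\frac{(2m)^{3/2}}{\sqrt T}+\frac{2m}{c}\right)\le\frac{\zeta}{m}. \tag{2}$$
Let $t=t(\delta)$ be as in Lemma 3.3. Put $\gamma=1/(c+4t)$ and $k=\lfloor M^\gamma\rfloor$.

**Bundles.** We give each checker $u$ an address $(\mathrm{ad}_1(u),\dots,\mathrm{ad}_c(u))\in[k]^c$. Checkers that own a common coin must differ in every coordinate, and each address may be used at most $s_0=\lceil6M/k^c\rceil$ times.

The $3M$ non-dummy checkers can be placed greedily. A checker shares coins with fewer than $9\Delta$ others, so the first rule leaves it at least $(k-9\Delta)^c\ge k^c/2$ addresses. Fewer than $3M/s_0\le k^c/2$ addresses are already full.

Next add dummies until every address is used exactly $s_0$ times. Then $|U|=s_0k^c\le7M$, so we have added at most $4M$ dummies.

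For $\alpha\in[c]$ and $\beta\in[k]$, the set $\{u:\mathrm{ad}_\alpha(u)=\beta\}$ is a bundle of size at most $7M/k$. Each checker lies in $c$ of these bundles. Apply Lemma 3.5 to this family to get $\omega_1,\dots,\omega_d$.

For $\mathbf u\in U^t$, define $\mathrm{ad}_\alpha(\mathbf u)\in[k]^t$ coordinatewise. If $\mathbf u$ is uniform, then $\mathrm{ad}_1(\mathbf u),\dots,\mathrm{ad}_c(\mathbf u)$ are independent and uniform.

**Tests.** A ***test*** is a tuple $\tau=(\mathbf v;e_1,\dots,e_m;\alpha_1,\dots,\alpha_m)$, where $\mathbf v\in V^t$, each $e_i=(\mathbf u_i,\mathbf v)$ is an edge of $\mathcal G^t$ at $\mathbf v$, and each $\alpha_i\in[c]$. Let $\mathcal T$ be the set of all tests, in a fixed order. Since $\mathcal G^t$ is biregular, in a uniformly random test each $e_i$ is uniform in $E^t$ and each $\mathbf u_i$ is uniform in $U^t$.

**Words.** There is one word for each $j=(i,\alpha,\boldsymbol\beta)\in[m]\times[c]\times[k]^t$. Its home is $i$, and its box is $\{\mathbf u:\mathrm{ad}_\alpha(\mathbf u)=\boldsymbol\beta\}$. A test $\tau$ involves the $m$ words
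$$j_i(\tau)=(i,\ \alpha_i,\ \mathrm{ad}_{\alpha_i}(\mathbf u_i)),\qquad i\in[m].$$
Note that $\mathbf u_i$ lies in the box of $j_i(\tau)$.

A word $j$ with home $i$ consists of $d$ ***segments***. Segment $y$ contains one letter for each test $\tau$ with $j_i(\tau)=j$, in the order of $\mathcal T$. This letter is
$$\big(\tau,\ \pi_{e_i}(\omega_y(\mathbf u_i))\big).$$

**Size of the system.** For a random test, $j_i(\tau)$ is uniform among the words with home $i$. So all words have the same length, and $\ell=md|\mathcal T|$. There are $n=mck^t=O(M^{1/4})$ words. Both $|\mathcal T|$ and $|\Sigma|$ are polynomial in $M$, and $d'=2^{O(M^{1-\gamma}\log M)}$. This gives the bounds stated in Lemma 4.1.

### 4.2 Analysis of the Word System

We need two facts about a uniformly random test $\tau$. Fix distinct homes $i$ and $i'$.

**Lemma 4.2.** *Suppose $\Phi$ is unsatisfiable, and one segment of each word is selected. The probability that the selected segments of $j_i(\tau)$ and $j_{i'}(\tau)$ have the same letter for $\tau$ is at most $\delta$.*

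*Proof.* We define randomized labelings of $\mathcal G^t$. To label $\mathbf u$, draw $\alpha\in[c]$ and use $\omega_y(\mathbf u)$, where $y$ is the selected segment of the word $(i,\alpha,\mathrm{ad}_\alpha(\mathbf u))$.

To label $\mathbf v$, draw $\alpha'\in[c]$ and an edge $e'=(\mathbf u',\mathbf v)$. Use $\pi_{e'}(\omega_{y'}(\mathbf u'))$, where $y'$ is the selected segment of $(i',\alpha',\mathrm{ad}_{\alpha'}(\mathbf u'))$.

All draws are uniform and independent. The expected fraction of satisfied edges equals the probability in the statement, so Lemma 3.3 applies. ∎

**Lemma 4.3.** *Let $X$ be a real function of $j_i(\tau)$, and let $Y$ be a real function of $j_{i'}(\tau)$. Then*
$$\mathbb E[XY]\le\mathbb E[X]\,\mathbb E[Y]+\tfrac1c\sqrt{\mathbb E[X^2]\,\mathbb E[Y^2]}.$$

*Proof.* Put $\bar X(\mathbf u)=\frac1c\sum_\alpha X(i,\alpha,\mathrm{ad}_\alpha(\mathbf u))$, and define $\bar Y$ in the same way. Averaging over $\alpha_i$ and $\alpha_{i'}$ and applying Cauchy–Schwarz gives
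$$\mathbb E[XY]=\mathbb E[\bar X(\mathbf u_i)\bar Y(\mathbf u_{i'})]\le\mathbb E[X]\,\mathbb E[Y]+\sqrt{\mathrm{Var}(\bar X)\,\mathrm{Var}(\bar Y)}.$$
For uniform $\mathbf u$, the $c$ summands of $\bar X$ are independent. Hence $\mathrm{Var}(\bar X)\le\mathbb E[X^2]/c$, and likewise $\mathrm{Var}(\bar Y)\le\mathbb E[Y^2]/c$. ∎

**Proof of Part 1 of Lemma 4.1.** Take $\lambda_1,\dots,\lambda_{d'}$ from Lemma 3.5. The run has $d'$ phases, and each phase has one step for every test, in order. A word consumes its $y$-th segment in the $y$-th phase in which its box is active.

Consider the step for $\tau=(\mathbf v;\dots)$ in phase $z$. By Lemma 3.5, each active word among $j_1(\tau),\dots,j_m(\tau)$ has next letter $(\tau,\lambda_z(\mathbf v))$. These words have distinct homes, so the step can serve all of them. The number of steps is $d'|\mathcal T|\le(1+\zeta)\ell/m$. ∎

**Proof of Part 2 of Lemma 4.1.** Fix a fluid run.

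*Cutting time into epochs.* Let $x_1\le\dots\le x_{nd}$ be the completion times of all segments, and let $x_0=0$. The $d$ ***epochs*** are the intervals $[x_{(a-1)n},x_{an})$ for $a\in[d]$.

Fix an epoch. Call a segment *present* if it is processed for positive time in this epoch, and let $L_j$ be the number of present segments of word $j$. Every present segment of a word, except possibly the last, completes strictly inside the epoch. Fewer than $n$ segments complete there, so $\sum_jL_j\le2n$.

Fix homes $i<i'$, and put $L=L_{j_i(\tau)}$ and $L'=L_{j_{i'}(\tau)}$. Each home has $n/m$ words, so
$$\mathbb E[L]\le2m,\qquad \mathbb E[L']\le2m .$$

Let $\mathrm{ov}(\tau)$ be the matched overlap, within this epoch, between the letters for $\tau$ in the words $j_i(\tau)$ and $j_{i'}(\tau)$. Each segment of these words has exactly one letter for $\tau$. Therefore $\mathrm{ov}(\tau)\le\min\{L,L'\}$. Also, $\mathrm{ov}(\tau)$ is at most the number $\mathrm{ag}(\tau)$ of pairs of present segments, one from each word, that have the same letter for $\tau$.

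*Both words have few present segments.* Independently for each word, select a uniformly random present segment, or an arbitrary segment if none is present. If $L,L'\le T$, the two selected segments agree on $\tau$ with probability at least $\mathrm{ag}(\tau)/T^2$. By Lemma 4.2,
$$\mathbb E\big[\mathrm{ov}(\tau)\,\mathbf 1[L\le T,\ L'\le T]\big]\le T^2\delta .$$

*One word has many present segments.* Put $X=\sqrt L\cdot\mathbf 1[L>T]$ and $Y=\sqrt{L'}$. Then $\mathrm{ov}(\tau)\,\mathbf 1[L>T]\le XY$. Since $X\le L/\sqrt T$, we have $\mathbb E[X]\le2m/\sqrt T$. Moreover, $\mathbb E[Y]\le\sqrt{2m}$, and both second moments are at most $2m$. By Lemma 4.3,
$$\mathbb E\big[\mathrm{ov}(\tau)\,\mathbf 1[L>T]\big]\le\frac{(2m)^{3/2}}{\sqrt T}+\frac{2m}{c}.$$
The case $L'>T$ is symmetric.

*Summing up.* We have shown that $\mathbb E[\mathrm{ov}(\tau)]\le\xi$. Letters for $\tau$ occur only in the words $j_1(\tau),\dots,j_m(\tau)$. Summing over epochs, pairs of homes and tests, the matched overlap is at most
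$$d\binom m2|\mathcal T|\,\xi\le m\xi\ell\le\zeta\ell,$$
where the last step uses (2). ∎

**Proof of Theorem 1.1.** Choose $\zeta$ so small that $(m-\varepsilon)(1+\zeta)/m<1-2m\zeta$. Given a formula with $M_0$ clauses, apply Theorem 3.1, Lemma 4.1 and Lemma 2.4 in turn.

The last factor in the time bound of Lemma 2.4 is $2^{O(M^{1/2}\log^2M)}$. So the construction time and the size $N$ of the job shop instance are at most
$$2^{O(M^{1-\gamma}\log M)}\le2^{O(M_0^{1-\gamma/2})}.$$

If the formula is satisfiable, the optimal makespan is at most $(1+\zeta)P/m$. Otherwise it is at least $(1-2m\zeta)P$. An $(m-\varepsilon)$-approximation separates the two cases.

Put $\gamma'=\gamma/2$. Since $(1-\gamma')(1+\gamma')<1$, a running time of $N^{(\log N)^{\gamma'}}$ is $2^{o(M_0)}$. This contradicts ETH. ∎

**Corollary 4.4.** *Makespan minimization with precedence constraints on $m$ unrelated machines has a polynomial-time $m$-approximation. Under ETH, for fixed $m\geq 2$ and $\varepsilon>0$, it has no polynomial-time $(m-\varepsilon)$-approximation, even when the precedence graph is a union of disjoint paths.*

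*Proof.* For the upper bound, run the tasks one at a time in topological order, each on its fastest machine.

For the lower bound, take a job shop instance with positive lengths. Treat each operation as a task that takes its given length on its own machine and $mP+1$ on every other machine. The optimum is at most $P$, so an $(m-\varepsilon)$-approximate schedule uses only the prescribed machines. ∎

### 4.3 Lower Bound for Total Completion Time

**Proof of Theorem 1.2.** Take $1/\zeta$ copies of the system of Lemma 4.1 over disjoint alphabets, and apply Lemma 2.4 to their union. The asymptotic size bounds do not change. Let $n$ and $P$ refer to the resulting instance. Every job has length $P/n$.

If $\Phi$ is satisfiable, run the copies one after another. The jobs of copy $a$ complete by time $a\zeta(1+\zeta)P/m$. Averaging over $a\in[1/\zeta]$ gives
$$\frac1n\sum_jC_j\le(1+\zeta)^2\,\frac{P}{2m}.$$

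If $\Phi$ is unsatisfiable, the union is $\zeta$-sequential, because a fluid run restricts to a fluid run of each copy. By Part 2 of Lemma 2.4, the $j$-th job to complete does so no earlier than $jP/n-2m\zeta P$. Hence
$$\frac1n\sum_jC_j\ge(1-4m\zeta)\,\frac P2 .$$

For small $\zeta$, the ratio of the two bounds exceeds $m-\varepsilon$. We conclude as in Theorem 1.1. ∎

## 5 Hardness of $(2-\varepsilon)$-Factor Approximation on Two Machines

In this section $m=2$. The exponent in Lemma 2.4 involves $n^*$ but not $n$. So we can afford polynomially many words with home 2, provided that only constantly many have home 1.

**Lemma 5.1.** *In time $\mathrm{poly}(M)$ we can construct from $\Phi$ a word system in which $4/\zeta$ words have home 1, with the following properties.*

***Part 1:*** *If $\Phi$ is satisfiable, there is a lockstep run with at most $(1+\zeta)^2\ell/2$ steps.*

***Part 2:*** *If $\Phi$ is unsatisfiable, the system is $\zeta$-sequential.*

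**Creating the word system.** Put
$$q=4/\zeta,\qquad Q=8q/\zeta,\qquad T=4(q^2+2)/\zeta,\qquad \delta=\zeta/(4T^2),\qquad t=t(\delta).$$
Use the game $\mathcal G^t$ without dummies, and let $D$ be its right degree. Fix orders on $V^t$ and $E^t$.

Apply Lemma 3.5 with the singleton bundles. Each box is then a single vertex $\mathbf u\in U^t$, and $d$ and $d'$ are constants. Fix a constant prime $p>\max\{q,256^t\}$, and identify the labels of each right vertex with distinct elements of $\mathbb Z_p$. Put $A=p/\zeta$.

The alphabet is $[q]\times E^t\times\mathbb Z_p$. There are two kinds of words.

- For each $j\in[q]$ there is a ***sender*** with home 1. It consists of $d'$ identical ***rounds***. A round lists the ***cells*** $(\mathbf v,1),\dots,(\mathbf v,A+p)$ for each $\mathbf v\in V^t$ in order. The cell $(\mathbf v,a)$ lists, for each edge $e$ at $\mathbf v$ in order, $Q$ copies of the letter $(j,e,a\bmod p)$.

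- For each $\mathbf u\in U^t$ there is a ***receiver*** with home 2. It consists of $d$ ***segments***. Segment $y$ goes through the neighbors $\mathbf v$ of $\mathbf u$ in order. Let $\sigma\in\mathbb Z_p$ be the projection of $\omega_y(\mathbf u)$ to $\mathbf v$. For $a=1,\dots,A$, and within this for each edge $e$ between $\mathbf u$ and $\mathbf v$ in order, the segment lists $Q$ copies of the ***row***
$$(1,e,a+\sigma),\ (2,e,a+2\sigma),\ \dots,\ (q,e,a+q\sigma).$$
We call $\sigma$ the ***slope*** of the row.

The senders have total length $\ell_1=qd'(A+p)Q|E^t|$, and the receivers have total length $\ell_2=qdAQ|E^t|$. Both are polynomial in $M$, and $\ell_2\le\ell_1\le(1+\zeta)^2\ell_2$.

**Proof of Part 1 of Lemma 5.1.** Take $\lambda_1,\dots,\lambda_{d'}$ from Lemma 3.5. In phase $z$, the senders consume round $z$ and every active receiver consumes one segment. The vertices $\mathbf v$ are handled in order. With $\sigma=\lambda_z(\mathbf v)$, we proceed as follows.

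1. Each sender $j$ consumes its first $(j\sigma\bmod p)$ cells for $\mathbf v$ alone.
2. For $a=1,\dots,A$, and for each edge $e=(\mathbf u,\mathbf v)$ in order, repeat the following $Q$ times. For $j=1,\dots,q$, sender $j$ consumes the letter $(j,e,a+j\sigma)$. Receiver $\mathbf u$ joins this step if it is active.
3. Each sender consumes its remaining cells for $\mathbf v$ alone.

By Lemma 3.5, the rows for $\mathbf v$ in the current segment of an active receiver have slope $\sigma$. So all these steps are valid. Each step consumes exactly one sender letter, so there are $\ell_1\le(1+\zeta)^2\ell/2$ steps. ∎

**Proof of Part 2 of Lemma 5.1.** Fix a fluid run. All overlap is between a sender and a receiver. At any time, the *current* cell and round of a sender are its first unfinished ones.

*Reading lists of slopes from the senders.* Let $\Gamma=\ell_1/(QD)$ be the total number of cells, over all senders and rounds. Cut time whenever a cell completes. This divides the time until the last sender finishes into at most $\Gamma$ ***ticks***. During a tick, each unfinished sender $j$ has one current cell $(\mathbf v_j,a_j)$.

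Give every cell a list, initially empty. For each tick and each ordered pair $j\ne j'$ of unfinished senders, add
$$(a_j-a_{j'})/(j-j')\in\mathbb Z_p$$
to the list of the current cell of $j$. The average list size, over all cells, is at most $q^2$.

Call a matched overlap between a letter of a cell and a letter of a row ***predicted*** if the slope of the row is in the list of the cell.

*Unpredicted overlap.* Suppose two letters $(j,e,a+j\sigma)$ and $(j',e,a+j'\sigma)$ of one row both have matched overlap in the same tick. Then $a_j\equiv a+j\sigma$ and $a_{j'}\equiv a+j'\sigma \pmod p$. So $\sigma$ is in the lists of both current cells. It follows that, in one tick, at most one letter of a row has unpredicted overlap. That overlap is at most $1$.

The rows that are processed entirely within one tick therefore contribute at most $\ell_2/q$ in total.

In any tick, a receiver has at most two rows that are processed partly inside and partly outside the tick. Only receivers adjacent to some $\mathbf v_j$ can have matched overlap in the tick, and there are at most $qD$ of them. So the remaining rows contribute at most $2qD\Gamma=2q\ell_1/Q$.

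The unpredicted overlap is thus at most $(1/q+2q/Q)\ell=\zeta\ell/2$.

*Predicted overlap.* Let $L(j,z,\mathbf u)$ be the set of segments of receiver $\mathbf u$ that are processed for positive time while round $z$ of sender $j$ is current. At most one segment of $\mathbf u$ straddles each boundary between two rounds of $j$. Hence, for all $j$ and $\mathbf u$,
$$\sum_{z=1}^{d'}|L(j,z,\mathbf u)|\le d+d'\le2d'.$$

Choose a sender $j$, a round $z$, an index $a\in[A+p]$ and an edge $e=(\mathbf u,\mathbf v)$, uniformly and independently. This selects a group of $Q$ equal letters in a uniformly random cell. These groups partition the sender letters. Let $\Lambda(j,z,\mathbf v,a)$ be the list of the selected cell. The group can have predicted overlap only if
$$\pi_e(\omega_y(\mathbf u))\in\Lambda(j,z,\mathbf v,a)\quad\text{for some }y\in L(j,z,\mathbf u). \tag{3}$$

By Markov's inequality, the probability that one of the two sets in (3) has more than $T$ elements is at most $(q^2+2)/T=\zeta/4$.

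Now fix $j$, $z$ and $a$. Label each $\mathbf u$ by $\omega_y(\mathbf u)$ for a uniformly random $y\in L(j,z,\mathbf u)$. Independently, label each $\mathbf v$ by a uniformly random element of $\Lambda(j,z,\mathbf v,a)$. Use an arbitrary label if the set is empty or the chosen element is not a label.

If (3) holds for an edge and both sets have size at most $T$, the edge is satisfied with probability at least $1/T^2$. By Lemma 3.3, such edges form a fraction of at most $T^2\delta=\zeta/4$.

So (3) holds for at most a $\zeta/2$ fraction of the groups. All receivers have the same home, so each sender letter has total overlap at most $1$. The predicted overlap is therefore at most $\zeta\ell_1/2$, and the whole matched overlap is at most $\zeta\ell$. ∎

**Proof of Theorem 1.3.** Apply Theorem 3.1, Lemma 5.1 and Lemma 2.4. Here $n^*=4/\zeta$ is constant, while $n$, $\ell$ and $|\Sigma|$ are polynomial in $M$. So the reduction takes time $M^{O(\log M)}$.

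If the formula is satisfiable, the optimal makespan is at most $(1+\zeta)^2P/2$. Otherwise it is at least $(1-4\zeta)P$. For small $\zeta$, the ratio exceeds $2-\varepsilon$. A polynomial-time $(2-\varepsilon)$-approximation would therefore decide 3SAT in time $M_0^{O(\log M_0)}$. ∎

## 6 Conclusions and Open Problems

Under ETH, the best constant ratio achievable in polynomial time for a job shop with $m$ machines is exactly $m$. This holds for both makespan and total completion time.

Our reductions take super-polynomial time, and we do not know whether the same bounds follow from $\mathrm P\ne\mathrm{NP}$ alone. For $m\ge3$, Theorem 1.1 excludes only a limited quasi-polynomial running time. Could an algorithm running in time $N^{\mathrm{polylog}\,N}$ achieve a ratio independent of $m$, for every fixed $m$?

Our chains rely on operations being uninterruptible. It would be interesting to know whether the ratio $2+\varepsilon$ for preemptive job shops [2] is optimal when $m$ is a large constant.

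## A Appendix

**Proof of Lemma 2.3.** A uniformly random string in $[6g]^{gb}$ agrees with a given string in at least $b$ positions with probability at most
$$\binom{gb}{b}(6g)^{-b}\le(e/6)^b<2^{-b}\le1/|\Sigma|.$$
So, by exhaustive search, we can choose strings $w_\sigma$ one after another such that any two agree in fewer than $b$ positions. Identify $[K]$ with $[gb]\times[6g]$, and put $F_\sigma=\{(a,w_\sigma(a)):a\in[gb]\}$. ∎

**Removing operations of length zero.** Consider an instance with $\nu$ operations in which every job has positive total length. Replace each length $x$ by $\nu^2x+1$.

Given a schedule of the new instance, divide all start times by $\nu^2$. This is a schedule of the old instance, and each completion time shrinks by a factor of at least $\nu^2$.

Conversely, take a schedule of the old instance. Sort the operations by start time, then by completion time, and then by position within their job. If two operations share a job or a machine, the earlier one in this order completes no later than the other starts. If an operation has rank $a\in\{0,\dots,\nu-1\}$ and old start time $x$, start it at $\nu^2x+a$. This is a schedule of the new instance. Since $C_j\ge1$, job $j$ completes in it by time $\nu^2C_j+\nu\le(1+1/\nu)\,\nu^2C_j$.

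Thus, apart from scaling, both objectives change by a factor of at most $1+1/\nu$. This tends to $1$ on our instances, so all the gaps above are preserved.
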